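\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=6.25in,textheight=9.25in,centering]{geometry}
\usepackage{amsmath,amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Ext}{\operatorname{Ext}}
\allowdisplaybreaks[1]
\title[Critical points on surfaces]{Critical points of eigenfunctions on surfaces}
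\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50, 35P20; Secondary 35B38, 81Q50}
\keywords{Laplace eigenfunctions, critical points, Gaussian curvature, random waves, Killing fields, semiclassical measures}

\begin{document}
\begin{abstract}
We prove that on every closed surface other than the torus, with any smooth metric, the number of critical points of a Laplace eigenfunction tends to infinity with the eigenvalue. On the torus the same holds unless the metric has a continuous symmetry. This answers a question of Yau for all closed surfaces outside the class containing the counterexample of Jakobson and Nadirashvili. On closed negatively curved surfaces, every eigenfunction of frequency $\lambda$ has at least $c\lambda$ local extrema. The sum of the fourth powers of its normalized extremal values is at least $c\lambda^2$, the order predicted by Berry's random-wave model. A uniform $L^p$ bound for one $p>4$, as in the Gaussian moment conjecture, gives $c\lambda^2$ extrema. The proofs rest on an exact identity relating the level curves of the energy density to Gaussian curvature and to the topology of the excursion sets.
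\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Berry's model \cite{Berry} compares high-frequency eigenfunctions of a chaotic system with Gaussian superpositions of plane waves. Let $(M,g)$ be a closed connected smooth surface, and consider real eigenfunctions
\begin{equation}\label{eq:eigen}
-\Delta_g e_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1,\qquad\lambda>0.
\end{equation}
In negative curvature the model makes predictions of two kinds. The first concerns values: the moments of $e_\lambda$ should converge to Gaussian moments. The second concerns shape: the numbers of nodal domains, critical points, and local extrema should be comparable to $\lambda^2$, as they are for random spherical harmonics \cite{NazarovSodin,CMW}.

Few of these predictions have been verified for individual eigenfunctions. Wang and Zhang \cite{WangZhang} recently proved the cubic case of the Gaussian moment conjecture for every eigenfunction, by means of a local identity that exposes the Gaussian curvature. It is natural to ask whether curvature also controls the shape of every eigenfunction.

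The most basic form of this question is due to Yau \cite{Yau1982,Yau1993,Yau1997}: must the number of critical points grow with the eigenvalue? Jakobson and Nadirashvili \cite{JN} found a metric on the two-torus with a sequence of eigenfunctions having boundedly many critical points. Their metric has a continuous symmetry. To our knowledge, the question has remained open for general metrics on the other closed surfaces, including hyperbolic and generic metrics.

We show that both the topology and the symmetry of this example are necessary. In negative curvature we also give quantitative bounds.

\subsection{Growth of the number of critical points}
Write $\Crit(e_\lambda)$ for the set of critical points and $\Ext(e_\lambda)$ for the set of local extrema. Their cardinalities may be infinite.

\begin{theorem}\label{thm:growth}
Suppose that a closed connected smooth surface $(M,g)$ carries a sequence of eigenfunctions \eqref{eq:eigen} with $\lambda\to\infty$ and $\#\Crit(e_\lambda)$ bounded. Then $M$ is a torus and $g$ has a nowhere vanishing Killing field.
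\end{theorem}

\begin{corollary}\label{cor:growth}
For every smooth metric on a closed connected surface other than the torus, and for every metric on the torus without a nonzero Killing field,
\[
\#\Crit(e_\lambda)\longrightarrow\infty\qquad\text{as }\lambda\to\infty
\]
along every sequence of real eigenfunctions.
\end{corollary}

The corollary needs no assumption on the curvature or on the geodesic flow. It covers the round sphere and all closed hyperbolic surfaces. For a generic metric the eigenfunctions are Morse functions \cite{Uhlenbeck}. Then $2\,\#\Ext=\#\Crit+\chi(M)$, so the number of local extrema tends to infinity as well.

The exception in Theorem~\ref{thm:growth} does occur. Proposition~\ref{prop:torus} gives symmetric tori with infinitely many eigenfunctions that have exactly four critical points.

\subsection{Extrema on negatively curved surfaces}

\begin{theorem}\label{thm:negative}
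Let $(M,g)$ be a closed connected surface with $K_g<0$. There is $c>0$ such that every eigenfunction \eqref{eq:eigen} has the following properties.

\textup{(i)} For some $t>0$, the set $\{|e_\lambda|>t\}$ has at least $c\lambda$ components. In particular,
\begin{equation}\label{eq:linear}
\#\Ext(e_\lambda)\ge c\lambda.
\end{equation}

\textup{(ii)} The extremal values satisfy
\begin{equation}\label{eq:fourth}
\sum_{x\in\Ext(e_\lambda)}e_\lambda(x)^4\ge c\lambda^2.
\end{equation}

\textup{(iii)} For $4<p\le\infty$, with the exponent read as $-4$ when $p=\infty$,
\begin{equation}\label{eq:conditional}
\#\Ext(e_\lambda)\ge c_p\,\lambda^2\,\|e_\lambda\|_{L^p(M)}^{-4p/(p-4)}.
\end{equation}
\end{theorem}

The bound \eqref{eq:fourth} has the order predicted by the random-wave model. Part~(iii) connects the two kinds of prediction. The sixth-moment case of the Gaussian moment conjecture would imply $\#\Ext(e_\lambda)\ge c\lambda^2$, and the conjectured bound $\|e_\lambda\|_\infty\le C_\varepsilon\lambda^\varepsilon$ would imply $\#\Ext(e_\lambda)\ge c_\varepsilon\lambda^{2-\varepsilon}$.

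\begin{remark}
We do not prove the count $c\lambda^2$ unconditionally, and Theorem~\ref{thm:growth} comes without a rate. A rate valid on all non-toral surfaces could be at most linear (Remark~\ref{rem:sphere}). Our method does not bound the number of nodal domains from below.
\end{remark}

\subsection{Relation to previous work}
Each nodal domain contains a local extremum. Lower bounds for nodal domains due to Ghosh, Reznikov, and Sarnak \cite{GRS}, Jung and Zelditch \cite{JungZelditch}, and Jang and Jung \cite{JangJung} therefore give critical points. These results use a reflection symmetry, together with arithmetic structure or equidistribution. Theorem~\ref{thm:growth} cannot be deduced from a nodal count, since there are spherical harmonics of arbitrarily high degree with two nodal domains \cite{Lewy}. In the other direction, Buhovsky, Logunov, and Sodin \cite{BLS} constructed eigenfunctions with infinitely many isolated critical points, and Polterovich and Sodin \cite{PolterovichSodin} bounded the number of high extrema lying in distinct nodal domains.

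The energy density used below is the classical $P$-function. Its elliptic equation in two dimensions is also classical; see Payne and Philippin \cite{PaynePhilippin} and Sperb \cite{Sperb}. Index formulas for critical points of planar elliptic equations were developed by Alessandrini and Magnanini \cite{AM}. We use the $P$-function equation to obtain estimates that are uniform in $\lambda$.

Lemma~\ref{lem:upper} is an analogue of the bilinear virial identities of Planchon and Vega \cite{PlanchonVega}. The crossing integral in Section~\ref{sec:negative} is a weighted form of Bonahon's intersection number \cite{Bonahon}. Our bilinear estimate is the one used in \cite[Section~2.2]{WangZhang}, and the treatment of large values adapts the Hal\'asz--Montgomery method \cite{Montgomery}.

\subsection{Proof outline and organization}
The energy density $P=e_\lambda^2+\lambda^{-2}|\nabla e_\lambda|^2$ is constant for a Euclidean plane wave. Section~\ref{sec:identities} proves the identity \eqref{eq:level}, which shows that $P$ can vary only at the cost of creating extrema. In Section~\ref{sec:growth}, a bound on the number of critical points makes $\log P$ equicontinuous away from a finite set. The eigenfunctions then behave like a single wave whose amplitude is constant along its fronts, and this produces a Killing field. A conservation law along gradient lines excludes every surface except the torus.

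In Section~\ref{sec:negative}, positive entropy supplies two crossing families of geodesics. Their interference makes $P$ oscillate at frequency $\lambda$. We show that a fixed part of the oscillation occurs where $P\le C\lambda^{1/2}$, which gives Theorem~\ref{thm:negative}. Section~\ref{sec:sharpness} contains the examples.

\subsection{Notation}
We abbreviate $K=K_g$ and $\Delta=\Delta_g$. Integrals over $M$ use $dV_g$. Vectors, covectors, and symmetric tensors are identified through $g$. For a real eigenfunction $u$ of frequency $\lambda$, not necessarily normalized, put
\[
h=\lambda^{-1},\qquad q=h^2|\nabla u|^2,\qquad P=u^2+q.
\]
The letters $C,c$ denote positive constants independent of $\lambda$. We write $\Op$ for semiclassical quantization, with the conventions of \cite{Zworski}.

\section{Curvature identities and integral estimates}\label{sec:identities}

\subsection{Level curves of the energy density}
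Note that
\begin{equation}\label{eq:gradP}
\nabla P=2u\nabla u+2h^2\nabla^2u\,\nabla u,
\end{equation}
so $\nabla P$ vanishes wherever $q$ does. We set $|\nabla P|^2/q=0$ at such points.

\begin{lemma}\label{lem:divergence}
On $\{\nabla u\ne0\}$, let $n=\nabla u/|\nabla u|$ and $Z=\nabla P/(2q)$. Then
\begin{equation}\label{eq:divergence}
Z=\nabla_nn-(\dv n)n,\qquad \dv Z=K.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:gradP} and the eigenvalue equation,
\[
Z=\frac{\nabla^2u\,\nabla u-\Delta u\,\nabla u}{|\nabla u|^2}.
\]
The component perpendicular to $n$ is $\nabla_nn$, and the component along $n$ is $-\dv n$. The Ricci identity gives $\dv(\nabla_nn)-n(\dv n)=K+\tr\bigl((\nabla n)^2\bigr)$. Hence
\[
\dv Z=K+\tr\bigl((\nabla n)^2\bigr)-(\tr\nabla n)^2=K-2\det\nabla n.
\]
The determinant vanishes because $\nabla n$ takes values in $n^\perp$.
\end{proof}

Let $b(t)$ be the number of components of $\{u^2>t\}$. Each component contains a local extremum, so
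\begin{equation}\label{eq:components}
b(t)\le\#\{x\in\Ext(u):u(x)^2>t\}.
\end{equation}

\begin{proposition}\label{prop:level}
If $t>0$ is a regular value of both $P$ and $u^2$, then
\begin{equation}\label{eq:level}
\int_{\{P=t\}}\frac{|\nabla P|}{2q}\dd s
=2\pi\chi\bigl(\{u^2\ge t\}\bigr)-\int_{\{P>t\}}K.
\end{equation}
Consequently, for every measurable $\phi\ge0$,
\begin{equation}\label{eq:energy}
\int_M\phi(P)\frac{|\nabla P|^2}{2q}
\le\int_0^\infty\phi(t)\Bigl(2\pi b(t)+\int_{\{P>t\}}|K|\Bigr)\dd t.
\end{equation}
\end{proposition}
\begin{proof}
Let $D=\{u^2\ge t\}$ and $\Omega=\{u^2\le t\le P\}$. At a critical point of $u$ we have $P=u^2$. Since $t$ is a regular value of $u^2$, the set $\Omega$ contains no critical point of $u$, and its boundary is the disjoint union of $\{P=t\}$ and $\partial D$.

On $\{P=t\}$, the outward normal component of $Z$ is $-|Z|$. On $\partial D$, the outward normal of $\Omega$ is $\nu=(\operatorname{sgn}u)n$. By \eqref{eq:divergence}, $\langle Z,\nu\rangle=\dv(-\nu)$, which is the geodesic curvature of $\partial D$ as the boundary of $D$. The divergence theorem and Gauss--Bonnet give
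\[
\int_\Omega K=-\int_{\{P=t\}}|Z|\dd s+2\pi\chi(D)-\int_DK.
\]
This is \eqref{eq:level}. Since $u$ has zeros, each component of $D$ has nonempty boundary, and so $\chi(D)\le b(t)$. Sard's theorem and the coarea formula now give \eqref{eq:energy}.
\end{proof}

\subsection{Two stress tensors}
Define the symmetric tensors
\[
T=h^2\nabla u\otimes\nabla u+\tfrac12(u^2-q)g,\qquad
S=h^2\bigl(\nabla u\otimes\nabla u-u\nabla^2u\bigr).
\]
The first is the usual stress-energy tensor. Direct differentiation, using \eqref{eq:gradP} and $\dv\nabla^2u=\nabla\Delta u+K\nabla u$, gives
\begin{gather}
\dv T=0,\qquad u^2-q=-\tfrac12h^2\Delta(u^2),\label{eq:T}\\
\tr S=P,\qquad\dv S=-h^2Ku\nabla u,\qquad (Pg-S)\nabla u=\tfrac12u\nabla P,\label{eq:S}\\
S=2h^2\nabla u\otimes\nabla u-\tfrac12h^2\nabla^2(u^2).\label{eq:S-weak}
\end{gather}

For normalized $u$ and $\lambda\ge1$ we use two standard estimates:
\begin{equation}\label{eq:standard}
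\|P\|_\infty\le C\lambda,\qquad\int_{B(x,r)}u^2\le Cr\quad(r>0).
\end{equation}
The first is H\"ormander's bound, combined with interior estimates on balls of radius $h$. The second is proved in \cite{Sogge2016} for $r\ge h$, and follows from the first for $r<h$. Since $\int P=2$, we also have $\int P^2\le C\lambda$.

\begin{lemma}\label{lem:upper}
If $\|u\|_2=1$ and $\lambda\ge1$, then $\|\nabla P\|_2\le C\lambda$.
\end{lemma}
\begin{proof}
Multiplying \eqref{eq:divergence} by $2q^2$ gives $q\Delta P-\langle\nabla q,\nabla P\rangle=2Kq^2$. This holds on all of $M$, because both sides vanish where $q=0$. Integration gives $\int\langle\nabla q,\nabla P\rangle=-\int Kq^2$. By \eqref{eq:T},
\begin{equation}\label{eq:virial}
\int|\nabla P|^2=\int\langle\nabla(u^2),\nabla P\rangle-\int Kq^2
=2\lambda^2\int(u^4-q^2)-\int Kq^2.
\end{equation}
It remains to bound $\int(u^4-q^2)$ from above.

Let $-\Delta f=u^2-\Vol(M)^{-1}$, and write a subscript $0$ for trace-free parts. Then $\tr T=u^2$ and $|T_0|^2=q^2/2$. The equation $\dv T=0$ and Bochner's formula give
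\[
-\int u^2\Delta f=2\int\langle T_0,(\nabla^2f)_0\rangle
\le\frac12\int q^2+\frac12\int(\Delta f)^2-\int K|\nabla f|^2.
\]
Therefore
\[
\int(u^4-q^2)\le\int(u^2+\Delta f)^2-2\int K|\nabla f|^2
\le\Vol(M)^{-1}+C\|\nabla f\|_2^2.
\]
Finally, $\|\nabla f\|_2^2$ is the integral of the Green function against $u(x)^2u(y)^2$. The Green function has a logarithmic singularity, so this integral is bounded by \eqref{eq:standard}.
\end{proof}

\section{Eigenfunctions with few critical points}\label{sec:growth}

Throughout this section, $u_k$ is a sequence of real eigenfunctions with $\lambda_k\to\infty$, each having at most $N$ critical points. After passing to a subsequence, the critical points converge to a finite set $\Sigma$. Put $M^*=M\setminus\Sigma$. Every compact subset of $M^*$ is free of critical points for large $k$. We often omit the index $k$.

\subsection{Compactness of the energy density}

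\begin{lemma}\label{lem:equicontinuity}
The functions $\log P_k$, for large $k$, are equicontinuous on each compact subset of $M^*$.
\end{lemma}
\begin{proof}
Let $B$ be a small closed geodesic disk without critical points, and let $f=\log P$. By Lemma~\ref{lem:divergence}, $\dv\bigl((P/q)\nabla f\bigr)=2K$ on $B$, and $P/q\ge1$. We first prove a weak maximum principle, by Stampacchia's argument:
\begin{equation}\label{eq:maximum}
\max_Bf\le\max_{\partial B}f+C|B|,\qquad\min_Bf\ge\min_{\partial B}f-C|B|.
\end{equation}
For $t\ge\max_{\partial B}f$, let $B_t=B\cap\{f>t\}$ and $I(t)=\int_B(f-t)_+$. Testing the equation against $(f-t)_+$ gives $\int_{B_t}|\nabla f|^2\le CI(t)$. The embedding $W_0^{1,1}\subset L^2$ gives
\[
I(t)\le C|B_t|^{1/2}\int_{B_t}|\nabla f|\le C|B_t|\,I(t)^{1/2}.
\]
Thus $I^{1/2}\le C|B_t|=-CI'$. It follows that $I^{1/2}$ starts below $C|B|$ and decreases at a fixed rate until it vanishes. This proves the first inequality in \eqref{eq:maximum}. The second follows by replacing $f$ with $-f$.

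Fix $0<\delta<1$. Choose $R$ so that, for $x$ in the given compact set and large $k$, the disk $\overline{B(x,R)}$ has no critical point and $C|B(x,R)|\le\delta/4$. Let $\tilde f$ be the truncation of $f$ to the interval $[f(x)-1,f(x)+1]$. Taking $\phi(t)=1/t$ on the corresponding range in \eqref{eq:energy}, and using $q\le P$, we obtain
\[
\int_M|\nabla\tilde f|^2\le C(N+1).
\]
Suppose that $d_g(x,y)=r<R$ and $|f(y)-f(x)|>\delta$. By \eqref{eq:maximum}, the oscillation of $\tilde f$ on $\partial B(x,\rho)$ is at least $\delta/2$ for every $\rho\in(r,R)$. Cauchy--Schwarz on these circles gives
\[
c\delta^2\log(R/r)\le\int_M|\nabla\tilde f|^2\le C(N+1).
\]
Hence $r$ is bounded below independently of $k$.
\end{proof}

Fix $x_0\in M^*$ and rescale $u_k$ so that $P_k(x_0)=1$. Since $M^*$ is connected, a subsequence satisfies
\[
P_k\longrightarrow p\quad\text{locally uniformly on }M^*,\qquad p>0.
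\]
On compact subsets of $M^*$, interior estimates bound $u$, $h\nabla u$, and $h^2\nabla^2u$. Applying \eqref{eq:energy} to an interval containing the local range of $P$ gives
\begin{equation}\label{eq:weighted}
\int_E\frac{|\nabla P|^2}{q}\le C_E\qquad(E\Subset M^*).
\end{equation}
In particular, $\nabla P_k\rightharpoonup\nabla p$ in $L^2_{\mathrm{loc}}(M^*)$.

\subsection{The limiting wave}
Put $s=u^2/P\in[0,1]$, so that $q=(1-s)P$.

\begin{lemma}\label{lem:rank-one}
Along a subsequence, $S_k$ converges in $L^2_{\mathrm{loc}}(M^*)$ to a tensor $S_\infty\in H^1_{\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$. We have $\dv S_\infty=0$, and $S_\infty/p$ is almost everywhere an orthogonal projection of rank one. Moreover, in $L^2_{\mathrm{loc}}(M^*)$,
\begin{equation}\label{eq:plane}
h^2\nabla u\otimes\nabla u-(1-s)S_\infty\to0,\qquad
h^2u\nabla^2u+sS_\infty\to0,
\end{equation}
and $T_k\rightharpoonup\frac12S_\infty$, $u_k^2\rightharpoonup\frac12p$.
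\end{lemma}
\begin{proof}
By \eqref{eq:S}, the trace-free part of $S$ has divergence $-\frac12\nabla P+O(h)$, which is bounded in $L^2_{\mathrm{loc}}$. On trace-free symmetric tensors, the divergence is a Cauchy--Riemann operator. Thus $S_k$ is bounded in $H^1_{\mathrm{loc}}$, as well as in $L^\infty_{\mathrm{loc}}$. Rellich's theorem gives a limit with $\tr S_\infty=p$ and $\dv S_\infty=0$.

By \eqref{eq:T} and \eqref{eq:S-weak}, $u^2-q\rightharpoonup0$ and $h^2\nabla u\otimes\nabla u\rightharpoonup\frac12S_\infty$. This proves the last two assertions. The third identity in \eqref{eq:S} gives
\begin{equation}\label{eq:aligned}
(pg-S_\infty)\,h\nabla u\longrightarrow0\quad\text{in }L^2_{\mathrm{loc}}.
\end{equation}
Taking the tensor product with $h\nabla u$ and passing to the weak limit yields $S_\infty^2=pS_\infty$. Since the trace is $p$, the projection $S_\infty/p$ has rank one. By \eqref{eq:aligned}, $h\nabla u$ lies asymptotically in its range. Together with $|h\nabla u|^2=(1-s)P$, this gives the first limit in \eqref{eq:plane}. The second follows from the definition of $S$.
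\end{proof}

The weight $1/q$ in \eqref{eq:weighted} is large along the crests of the wave. It forces the limiting amplitude to be constant along the fronts.

\begin{lemma}\label{lem:fronts}
Almost everywhere on $M^*$, $S_\infty\nabla p=p\nabla p$.
\end{lemma}
\begin{proof}
Let $Y$ be a smooth vector field with compact support in an oriented chart of $M^*$. For $f\in C^1[0,1]$, set $v=f(s)\,u\,hYu$. Stokes' theorem gives $\int h\,dv\wedge dP=0$. Modulo a multiple of $dP$,
\[
h\,dv=\bigl(f(s)+2sf'(s)\bigr)h^2(Yu)\,du+f(s)\,h^2u\,\nabla^2u(Y,\cdot)+O(h).
\]
Since $\nabla P$ is locally bounded in $L^2$, \eqref{eq:plane} gives
\begin{equation}\label{eq:null}
\int(\mathcal Lf)(s)\,(S_\infty Y)\wedge dP\longrightarrow0,\qquad
\mathcal Lf=(1-2s)f+2s(1-s)f'.
\end{equation}

Fix $\varepsilon>0$ and write $s=\cos^2\vartheta$ with $0\le\vartheta\le\pi/2$. Because $1/\sin\vartheta$ is not integrable at zero, there is $\beta\in C_c^\infty((0,\pi/2))$ with
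\[
0\le\beta\le\frac\varepsilon{\sin\vartheta},\qquad\int_0^{\pi/2}\beta\dd\vartheta=\frac\pi2.
\]
Define $f$ by $f\sin\vartheta\cos\vartheta=\int_0^\vartheta(\beta-1)$. The right side equals $-\vartheta$ near $0$ and $\pi/2-\vartheta$ near $\pi/2$. Hence $f$ is a smooth function of $s\in[0,1]$, and
\[
\mathcal Lf=-\frac{d}{d\vartheta}(f\sin\vartheta\cos\vartheta)=1-\beta.
\]
Now $\beta\le\varepsilon(P/q)^{1/2}$. By \eqref{eq:null} and \eqref{eq:weighted},
\[
\Bigl|\int(S_\infty Y)\wedge dp\Bigr|
\le\limsup_{k\to\infty}\Bigl|\int\beta\,(S_\infty Y)\wedge dP\Bigr|\le C_Y\varepsilon.
\]
Since $\varepsilon$ and $Y$ are arbitrary, $\nabla p$ lies in the range of $S_\infty$ almost everywhere.
\end{proof}

\begin{proposition}\label{prop:killing}
There is a smooth Killing field $X$ on $M$, defined locally up to sign, such that $|X|=1/p$ and $S_\infty X=0$ on $M^*$.
\end{proposition}
\begin{proof}
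The tensor $Q=pS_\infty-\frac12p^2g$ belongs to $H^1_{\mathrm{loc}}(M^*)$. It is trace-free and nowhere zero, and
\[
\dv Q=S_\infty\nabla p-p\nabla p=0.
\]
It is therefore locally the real part of a nonvanishing holomorphic quadratic differential. In a natural coordinate $\xi+i\eta$ for that differential,
\[
pS_\infty=d\xi\otimes d\xi,\qquad g=p^{-2}(d\xi^2+d\eta^2).
\]
Lemma~\ref{lem:fronts} says that $\partial_\eta p=0$. Thus $X=\partial_\eta$ is a Killing field on $M^*$, defined up to sign, with the stated properties.

Let $z\in\Sigma$ and choose an oriented disk about $z$, with rotation $J$. Write $\nabla X=\omega J$. The Killing equations state that $(X,\omega)$ is parallel for a connection on $TM\oplus\R$ whose coefficients involve only the metric and $K$. This connection is smooth on the whole disk. Parallel transport along rays shows that $|(X,\omega)|$ is bounded above and below near $z$ and that radial limits exist. Parallel transport around the circle of radius $r$ changes $(X,\omega)$ by $O(r)$. Hence there is no sign change around $z$, and all radial limits agree. The section $(X,\omega)$ is thus the radial parallel transport of a single vector at $z$, and it extends smoothly.
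\end{proof}

\subsection{Proof of Theorem~\ref{thm:growth}}
Let $\widetilde M=M$ if $M$ is orientable, and let $\widetilde M$ be the orientation cover otherwise. Lift all the preceding objects to $\widetilde M$. A Killing field is holomorphic, so the square of $X$ is a nonzero holomorphic section of the square of the holomorphic tangent bundle. Hence $\chi(\widetilde M)\ge0$.

If $\widetilde M$ is a sphere, then $X$ is globally defined. If $\widetilde M$ is a torus, the square of $X$ is constant in a flat conformal coordinate. Then $X$ is again globally defined, and it has no zeros. This proves the theorem when $M$ itself is a torus. It remains to exclude the cases where $\widetilde M$ is a sphere or $M$ is a Klein bottle.

Since $X$ is Killing and $\dv T_k=0$, the one-forms
\[
\alpha=*X,\qquad\alpha_k=*(T_kX)
\]
are closed on $\widetilde M$. By Lemma~\ref{lem:rank-one} and $S_\infty X=0$, the forms $\alpha_k$ are locally bounded and tend weakly to zero on $\widetilde M\setminus\Sigma$. We claim that
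\begin{equation}\label{eq:primitives}
\alpha=dA,\qquad\alpha_k=c_k\,dA+d\Psi_k,\qquad c_k\to0,
\end{equation}
where $\Psi_k$ is real-valued and $A$ is nonconstant, with values in $\R$ or in a circle.

On the sphere this holds with $c_k=0$. For the Klein bottle, let $\iota$ be the deck transformation. It preserves $u_k$ and maps $X$ to $\pm X$. Thus $[\alpha]$ and $[\alpha_k]$ lie in the same eigenspace of $\iota^*$ on $H^1(\widetilde M;\R)$. Since $\iota^*$ is an integral involution of determinant $-1$, this eigenspace is a rational line. Also $[\alpha]\ne0$, because $\alpha$ has no zeros. Therefore $\alpha$ has discrete periods and $[\alpha_k]=c_k[\alpha]$. Pairing with a closed one-form supported off $\Sigma$ shows that $c_k\to0$. This proves \eqref{eq:primitives}.

Normalize $\Psi_k$ to vanish at a fixed point outside $\Sigma$. By Arzel\`a--Ascoli, $\Psi_k\to0$ locally uniformly off $\Sigma$. Choose a short closed interval $I$ in the range of $A$ that avoids $A(\Sigma)$, and let $E=A^{-1}(I)$. On this compact set we regard $A$ as real-valued.

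Since $u_k^2\rightharpoonup p/2$, there are $c_0>0$ and points $x_k$ with $A(x_k)$ in the middle third of $I$ and $u_k(x_k)^2\ge c_0$. Changing the sign of $u_k$, assume that $u_k(x_k)>0$. Follow the ascending gradient line $\gamma$ of $u_k$ from $x_k$. For large $k$ there is no critical point in $E$, so $\gamma$ leaves $E$ in finite time. Up to the first exit, $A$ changes by at least $|I|/3$.

The tangent of $\gamma$ is parallel to $\nabla u$. By the definition of $T$, the restrictions to $\gamma$ therefore satisfy
\begin{equation}\label{eq:gradient-line}
\alpha_k=\tfrac12(u^2-q)\,dA.
\end{equation}
Moreover, $u$ is monotone on $\gamma$, and $u$ and $h\nabla u$ are bounded on $E$. Hence
\[
\int_\gamma q\,|dA|\le Ch\int_\gamma|\nabla u|\dd s=Ch\int_\gamma du\le Ch.
\]
Equations \eqref{eq:primitives} and \eqref{eq:gradient-line} give $\int_{\gamma'}u^2\dd A=o(1)$, uniformly over initial subarcs $\gamma'$ of $\gamma$. The function $u^{-2}$ is positive, decreasing along $\gamma$, and at most $c_0^{-1}$. The second mean value theorem yields
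\[
\frac{|I|}3\le\Bigl|\int_\gamma u^{-2}\,u^2\dd A\Bigr|
\le c_0^{-1}\sup_{\gamma'}\Bigl|\int_{\gamma'}u^2\dd A\Bigr|=o(1).
\]
This contradiction proves Theorem~\ref{thm:growth}, and hence Corollary~\ref{cor:growth}.\qed

\section{Quantitative estimates in negative curvature}\label{sec:negative}

We now assume $K<0$ and $\|u\|_2=1$. Theorem~\ref{thm:negative} will follow from Proposition~\ref{prop:level} and the next lower bound.

\begin{proposition}\label{prop:lower}
There are $c,C>0$ such that, for all sufficiently large $\lambda$,
\begin{equation}\label{eq:lower}
\int_{\{P\le C\lambda^{1/2}\}}|\nabla P|^2\ge c\lambda^2.
\end{equation}
\end{proposition}

If this failed, it would fail along a sequence with $\lambda\to\infty$, $C\to\infty$, and $c\to0$. It is therefore enough to prove \eqref{eq:lower} along any sequence having a semiclassical measure $\mu$, with constants that may depend on the sequence. Recall that $\mu$ is a probability measure on $S^*M$, invariant under the geodesic flow.

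\subsection{Crossing geodesics}
Write $\mu=\mu^{\mathrm{per}}+\mu^c$, where $\mu^{\mathrm{per}}$ is the restriction of $\mu$ to the countable union of closed geodesics.

\begin{lemma}\label{lem:crossing}
The support of $\mu^c$ contains two nonparallel covectors $\omega_1,\omega_2$ over a common point $x_0$. For every $x\in M$, the geodesics through $x$ have $\mu^c$-measure zero.
\end{lemma}
\begin{proof}
Anantharaman \cite{Anantharaman} proved that $\mu$ has positive entropy. Since $\mu^{\mathrm{per}}$ has entropy zero, $\supp\mu^c$ carries an ergodic measure of positive entropy. Its conditional measures on stable and unstable manifolds are nonatomic \cite{LedrappierYoung}. At almost every point they therefore charge both sides of that point, at arbitrarily small distances.

Lift a typical geodesic to the universal cover, and let $\zeta_-,\zeta_+$ be its endpoints. On its left we find two nearby geodesics from the lifted support, with endpoints $(\zeta_-,\zeta_+')$ and $(\zeta_-',\zeta_+)$. Along the left boundary arc these points occur in the order $\zeta_-,\zeta_-',\zeta_+',\zeta_+$. The two pairs are linked, so the two geodesics cross transversally.

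Suppose that the geodesics through $x$ had positive measure. By Poincar\'e recurrence, almost all of them return to $x$. In negative curvature there are only countably many geodesic loops at $x$, so a single orbit has positive $\mu^c$-measure. Such an orbit is closed, which is a contradiction.
\end{proof}

Fix small neighborhoods $\mathcal O_j\subset T^*M$ of $(x_0,\omega_j)$, for $j=1,2$. Let $\mathcal G_j$ be the space of short oriented geodesic segments issuing from $\mathcal O_j$. On $\mathcal O_j$ we have $d\mu=dm_j\dd t$, where $m_j=m_j^{\mathrm{per}}+m_j^c$ is a measure on $\mathcal G_j$. We regard a function on $\mathcal G_j$ as a symbol on $\mathcal O_j$, homogeneous of degree zero and constant along the flow.

We may choose these sets so that any $\gamma_1\in\mathcal G_1$ and $\gamma_2\in\mathcal G_2$ cross exactly once, transversally. Denote their unit covectors at the crossing by $\xi_1,\xi_2$.

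\subsection{Products of transversal waves}
Put $\|f\|_*=\|f\|_2+h^{-1}\|(h^2\Delta+1)f\|_2$.

\begin{lemma}\label{lem:bilinear}
\textup{(i)} Let $\psi_1,\psi_2\in C_c^\infty(T^*M)$. Suppose that no unit covector in $\supp\psi_1$ is parallel to a unit covector in $\supp\psi_2$ over the same point. Then
\[
\|\Op(\psi_1)f_1\cdot\Op(\psi_2)f_2\|_2\le C\|f_1\|_*\|f_2\|_*.
\]

\textup{(ii)} If the $\mathcal O_j$ are sufficiently small, there is a smooth $J>0$ on $\mathcal G_1\times\mathcal G_2$ such that, for $a_j,b_j\in C_c^\infty(\mathcal O_j)$,
\[
\int_M\prod_{j=1}^2\Op(a_j)u\,\overline{\Op(b_j)u}
\longrightarrow\iint\prod_{j=1}^2(a_j\overline{b_j})(\xi_j)\,J\dd m_1\dd m_2.
\]
\end{lemma}
\begin{proof}
By a partition of unity, we may assume that the supports are small. If $\supp\psi_j$ misses $S^*M$, ellipticity and Bernstein's inequality give $\|\Op(\psi_j)f_j\|_\infty\le C\|f_j\|_*$, and (i) follows.

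Near a point of $S^*M$, choose coordinates in which $x_1$ increases along the geodesics. There $h^2\Delta+1$ is microlocally an elliptic multiple of an evolution operator in $x_1$. Modulo $O(h^\infty)$, its short-time propagator has the form
\[
E_jF(x)=h^{-1/2}\int e^{i\varphi_j(x,\eta)/h}\sigma_j(x,\eta;h)F(\eta)\dd\eta,
\qquad|\nabla_x\varphi_j|=1,\quad\partial_\eta\nabla_x\varphi_j\ne0.
\]
Here $F$ is the unitary semiclassical Fourier transform of the Cauchy data and $\sigma_j$ is elliptic; see \cite{KTZ} and \cite[Chapter~10]{Zworski}.

The product $E_1F_1\cdot E_2F_2$ equals $\mathcal E(F_1\otimes F_2)$, where $\mathcal E$ is an oscillatory integral operator on $\R^2$ with phase $\varphi_1(x,\eta_1)+\varphi_2(x,\eta_2)$. The vector $\partial_\eta\nabla_x\varphi_j$ is nonzero and perpendicular to $\nabla_x\varphi_j$. By transversality, the mixed Hessian of this phase is invertible. Hence $\mathcal E$ is bounded on $L^2$ by H\"ormander's theorem \cite[Theorem~2.1.1]{Sogge}.

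Duhamel's formula expresses $\Op(\psi_j)f_j$, up to a negligible error, as $\int\mathbf1_{\{x_1>\tau\}}E_{j,\tau}F_{j,\tau}\dd\tau$, with $\int\|F_{j,\tau}\|_2\dd\tau\le C\|f_j\|_*$. Minkowski's inequality proves (i).

For (ii), $u$ is an exact solution, so $u=E_jF_j$ microlocally on $\mathcal O_j$ with $F_j$ bounded in $L^2$. The phase space of $F_j$ parametrizes $\mathcal G_j$. By Egorov's theorem, the semiclassical measure of $F_j$ is a smooth positive multiple of $m_j$. Applying $\Op(a_j)$ multiplies the principal amplitude by $a_j(x,\nabla_x\varphi_j)$.

Let $\mathcal E_a$ and $\mathcal E_b$ be the resulting product operators. They are associated with the same canonical graph, which maps $(\gamma_1,\gamma_2)$ to the covector $\xi_1+\xi_2$ at the crossing point. Thus $\mathcal E_b^*\mathcal E_a$ is a pseudodifferential operator. Its principal symbol is $\prod_j(a_j\overline{b_j})(\xi_j)$ times a fixed smooth positive function. The semiclassical measure of $F_1\otimes F_2$ is the product of the two measures, and (ii) follows.
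\end{proof}

\subsection{Large values}
Choose $\varrho\in\mathcal S(\R)$ with $\varrho(0)=1$ and $\widehat\varrho$ supported in a small interval. Let $\Pi=\varrho(\lambda-\sqrt{-\Delta})$. Then $\Pi u=u$ and $\|\Pi f\|_*\le C\|f\|_2$. For fixed $A_j=\Op(\psi_j')$ with $\psi_j'\in C_c^\infty(T^*M)$, define
\[
\mathcal Tf=(\Pi f,\ h\nabla\Pi f,\ A_1\Pi f,\ A_2\Pi f).
\]
The kernel of $\Pi\Pi^*$ and its semiclassical derivatives are $O_\rho(\lambda^{1/2})$ at distance at least $\rho/2$ from the diagonal \cite[Section~5.1]{Sogge}. The $A_j$ are pseudolocal and bounded on $L^\infty$. Hence
\begin{equation}\label{eq:kernel}
|\mathcal T\mathcal T^*(x,y)|\le C_{\rho,A_1,A_2}\,\lambda^{1/2}\qquad(d_g(x,y)\ge\rho).
\end{equation}

Partition $M$ into finitely many cells $B$ of diameter at most $\rho$. We can arrange them into $C_0$ classes so that distinct cells in one class are $\rho$-separated. Here $C_0$ depends only on $M$.

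\begin{lemma}\label{lem:large}
There is $L=L(\rho,A_1,A_2)$ such that, for large $\lambda$, there are $f_B\in L^2(M)$ with
\[
\sum_B\|f_B\|_2^2\le2C_0,\qquad\sup_B|\mathcal T(u-f_B)|\le L\lambda^{1/4}.
\]
\end{lemma}
\begin{proof}
Let $\Lambda=L\lambda^{1/4}$. The set $\mathcal K_B=\{f\in L^2:\sup_B|\mathcal Tf|\le\Lambda\}$ is closed, convex, and balanced. Let $u-f_B$ be its nearest point to $u$. Since $0\in\mathcal K_B$, both $f_B$ and $u-f_B$ have norm at most one. For $f\in\mathcal K_B$,
\[
\operatorname{Re}\langle f_B,f\rangle\le\operatorname{Re}\langle f_B,u-f_B\rangle\le1.
\]
Taking $f=0$ in the first inequality, and then using homogeneity, gives
\[
\operatorname{Re}\langle f_B,u\rangle\ge\|f_B\|_2^2,\qquad
|\langle f_B,f\rangle|\le\Lambda^{-1}\sup_B|\mathcal Tf|\quad(f\in L^2).
\]
Let $B\ne B'$ belong to one class. Apply the last inequality for $B'$ to the columns of $\mathcal T^*$ at points of $B$. By \eqref{eq:kernel}, $\sup_B|\mathcal Tf_{B'}|\le C\Lambda^{-1}\lambda^{1/2}$. A second application gives $|\langle f_B,f_{B'}\rangle|\le CL^{-2}$.

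Choose $L$ so that these cross terms sum to at most one. For the sum $V=\sum\|f_B\|_2^2$ over one class,
\[
V\le\operatorname{Re}\Bigl\langle\sum f_B,u\Bigr\rangle\le\Bigl\|\sum f_B\Bigr\|_2\le(V+1)^{1/2}.
\]
Therefore $V\le2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix a smooth vector field $Y$ with $(\omega_1+\omega_2)(Y)>0$. Choose $0\le\psi_j\le1$ with $\psi_j(x_0,\omega_j)=1$, supported in a much smaller neighborhood of $(x_0,\omega_j)$ than $\mathcal O_j$.

Let $\varepsilon>0$. Since $m_j^{\mathrm{per}}$ and $m_j^c$ are mutually singular, there are smooth functions $0\le a_j\le1$ on $\mathcal G_j$ with
\[
\int a_j\dd m_j^{\mathrm{per}}\le\varepsilon,\qquad\int(1-a_j)\dd m_j^c\le\varepsilon.
\]
Set $A_j=\Op(\psi_ja_j)$ and $w_j=A_ju$. Because $a_j$ is constant along the flow, the principal symbol of $h^{-1}[h^2\Delta,A_j]$ contains no derivative of $a_j$. Consequently $\|A_j\Pi f\|_*\le C\|f\|_2$ for small $h$, with $C$ independent of $\varepsilon$. In the rest of the proof, $c$ and $C$ are independent of $\varepsilon$. Lemma~\ref{lem:bilinear}(i) gives $\|w_1w_2\|_2\le C$.

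\emph{Step 1: correlation with $\nabla P$.} The function $hYP$ is a finite sum of products of semiclassical derivatives of $u$. Its symmetrized principal symbol at a pair of covectors $(\xi,\xi')$ over the same point is
\[
i(\xi+\xi')(Y)\,\bigl(1-\langle\xi,\xi'\rangle\bigr).
\]
The semiclassical wavefront set of $w_1w_2$ lies near $(x_0,\omega_1+\omega_2)$. Two nonparallel unit covectors are determined, up to order, by their sum. Insert a microlocal partition of unity in each factor $u$ of $hYP$. All terms are then $O(h^\infty)$ against $\overline{w_1w_2}$, except those with one factor in $\mathcal O_1$ and the other in $\mathcal O_2$. Lemma~\ref{lem:bilinear}(ii) gives
\[
\int hYP\,\overline{w_1w_2}\longrightarrow
2i\iint(\xi_1+\xi_2)(Y)\bigl(1-\langle\xi_1,\xi_2\rangle\bigr)
\prod_{j=1}^2(\psi_ja_j)(\xi_j)\,J\dd m_1\dd m_2.
\]
The integrand is nonnegative, and $(x_0,\omega_j)\in\supp\mu^c$. For all sufficiently small $\varepsilon$, we conclude that
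\begin{equation}\label{eq:correlation}
\liminf_{\lambda\to\infty}\int h|\nabla P|\,|w_1w_2|\ge c.
\end{equation}

\emph{Step 2: the set of large values.} By Lemma~\ref{lem:crossing} and compactness, we can choose $\rho>0$ so that the segments meeting any ball of radius $3\rho$ have $m_j^c$-measure at most $\varepsilon$. Apply Lemma~\ref{lem:large} with this $\rho$, and let
\[
\Omega=\{P>4L^2\lambda^{1/2}\}.
\]
We have $\mathcal Tu=(u,h\nabla u,w_1,w_2)$. On $\Omega\cap B$, therefore, $|\mathcal Tu|\ge2|\mathcal T(u-f_B)|$, and
\begin{equation}\label{eq:dominated}
|w_1|,\,|w_2|\le|\mathcal Tu|\le2|\mathcal Tf_B|.
\end{equation}

Use a fixed microlocal partition near $x_0$ to write $\mathcal Tf_B=F_{B,1}+F_{B,2}+O(h^\infty)$, where $F_{B,j}$ is microlocalized away from the directions parallel to those in $\mathcal O_j$. Each component of $\mathcal Tf_B$ has $\|\cdot\|_*$-norm at most $C\|f_B\|_2$. Considering which of $|F_{B,1}|$ and $|F_{B,2}|$ is larger, \eqref{eq:dominated} gives
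\[
|w_1w_2|\le4|F_{B,1}|\,|w_1|+4|F_{B,2}|\,|w_2|+O(h^\infty)\quad\text{on }\Omega\cap B.
\]

Choose smooth $0\le\theta_{j,B}\le1$ on $\mathcal G_j$, equal to one on the segments meeting the $\rho$-neighborhood of $B$, and supported on those meeting its $2\rho$-neighborhood. On $B$, the function $w_j$ agrees up to $O(h^\infty)$ with $w_{j,B}=\Op(\psi_ja_j\theta_{j,B})u$. The factor $a_j\theta_{j,B}$ is constant along the flow, so
\[
\limsup_{\lambda\to\infty}\|w_{j,B}\|_*^2\le C\int a_j^2\theta_{j,B}^2\dd m_j\le C\varepsilon.
\]
Apply Lemma~\ref{lem:bilinear}(i) to $F_{B,j}w_{j,B}$ and sum over $B$. This yields
\begin{equation}\label{eq:high}
\limsup_{\lambda\to\infty}\int_\Omega|w_1w_2|^2
\le C\varepsilon\limsup_{\lambda\to\infty}\sum_B\|f_B\|_2^2\le C\varepsilon.
\end{equation}

\emph{Step 3: conclusion.} Split the integral in \eqref{eq:correlation} over $\Omega$ and its complement. Cauchy--Schwarz, Lemma~\ref{lem:upper}, and \eqref{eq:high} give
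\[
c\le C\liminf_{\lambda\to\infty}h\|\nabla P\|_{L^2(M\setminus\Omega)}+C\sqrt\varepsilon.
\]
Fixing $\varepsilon$ sufficiently small proves \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:negative}}
Every eigenfunction \eqref{eq:eigen} has at least two nodal domains, and $\max u^2\ge\Vol(M)^{-1}$. After decreasing the constants, we may therefore assume that $\lambda$ is large. Taking $\phi(t)=2t\,\mathbf1_{\{t\le\tau\}}$ in \eqref{eq:energy} and using $q\le P$ gives
\begin{equation}\label{eq:count}
\int_{\{P\le\tau\}}|\nabla P|^2
\le\int_0^\tau2t\Bigl(2\pi b(t)+\int_{\{P>t\}}|K|\Bigr)\dd t
\le\tau^2\Bigl(2\pi\sup_{t>0}b(t)+C\Bigr).
\end{equation}
With $\tau=C\lambda^{1/2}$, Proposition~\ref{prop:lower} gives $\sup_tb(t)\ge c\lambda$. This proves (i).

Letting $\tau\to\infty$ in the first inequality of \eqref{eq:count} and using \eqref{eq:components}, we obtain
\[
c\lambda^2\le\int|\nabla P|^2\le2\pi\sum_{x\in\Ext(u)}u(x)^4+\int|K|P^2.
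\]
The last term is $O(\lambda)$ by \eqref{eq:standard}, which proves (ii).

For (iii), interior estimates on balls of radius $h$ give $\|h\nabla u\|_p+\|h^2\nabla^2u\|_p\le C\|u\|_p$. By \eqref{eq:gradP}, $|\nabla P|\le2\lambda P^{1/2}(|u|+h^2|\nabla^2u|)$. For $4<p<\infty$, H\"older's inequality yields
\[
\int_{\{P>\tau\}}|\nabla P|^2\le C_p\lambda^2\tau^{-(p-4)/2}\|u\|_p^p.
\]
Take $\tau=C_p'\|u\|_p^{2p/(p-4)}$ with $C_p'$ large, or $\tau=C\|u\|_\infty^2$ if $p=\infty$. Then $\int_{\{P\le\tau\}}|\nabla P|^2\ge c\lambda^2$. Since $\sup_tb(t)\ge2$, the constant term in \eqref{eq:count} can be absorbed, and \eqref{eq:conditional} follows.\qed

\section{Sharpness}\label{sec:sharpness}

The following variant of the construction of Jakobson and Nadirashvili \cite{JN} shows that symmetric tori must be excluded from Corollary~\ref{cor:growth}. We use a sheared lattice, which removes the need for a special profile.

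\begin{proposition}[Sharpness of Theorem~\ref{thm:growth}]\label{prop:torus}
Let $W>0$ be a smooth function of period one with exactly two critical points per period, both nondegenerate. Equip
\[
M=\R^2/\bigl(\mathbb Z(0,2\pi)+\mathbb Z(1,\pi/2)\bigr)
\]
with the metric $g=W(x)(dx^2+dy^2)$. Then there are real eigenfunctions with $\lambda\to\infty$ that have exactly four critical points.
\end{proposition}
\begin{proof}
The self-adjoint problem
\[
-\varphi''+\varphi=\lambda^2W\varphi,\qquad\varphi(x+1)=-i\varphi(x),
\]
has eigenvalues tending to infinity. For each solution, $u=\operatorname{Re}(\varphi(x)e^{iy})$ is an eigenfunction on $M$.

The WKB construction, carried to high order, gives an exact solution of the differential equation on $[0,2]$ of the form
\[
\varphi_+=a_\lambda(x)\exp\Bigl(i\lambda\int_0^xv_\lambda\Bigr)+O_{C^2}(\lambda^{-5}).
\]
Here $a_\lambda$ and $v_\lambda$ are real and periodic, and converge smoothly to $W^{-1/4}$ and $W^{1/2}$. In the basis $\varphi_+,\overline{\varphi_+}$, translation by one is a diagonal unitary matrix up to $O(\lambda^{-4})$. Its eigenvalues are $\pm i$, because $\varphi$ and $\overline\varphi$ are eigenvectors. These eigenvalues are separated, so a multiple of $\varphi$ has coordinates within $O(\lambda^{-4})$ of one of the basis vectors. With this normalization, $|\varphi|^2\to W^{-1/2}$ in $C^2$.

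For large $\lambda$, the periodic function $|\varphi|$ is thus positive and has exactly two critical points per period. For each $x$, the equation $u_y=0$ holds at the two values of $y$ where $\varphi(x)e^{iy}$ is real. At those points $u_x=\pm|\varphi|'(x)$. Hence $u$ has exactly four critical points.
\end{proof}

\begin{remark}\label{rem:sphere}
On the round sphere, the harmonic $\operatorname{Re}(x_1+ix_2)^n$, $n\ge2$, has frequency $\sqrt{n(n+1)}$. Its critical points are the two poles and $2n$ points on the equator. Thus the growth in Corollary~\ref{cor:growth} cannot be faster than linear in general.
\end{remark}

\end{document}
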